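\documentclass{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title{On the number and shape of partitions in any dimension\footnote{The point of departure is L.~Euler, \emph{Observationes analyticae variae de combinationibus} (E158), read in J.~Bell's translation.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

1. Fix an integer $d\ge1$ and put $N=d+1$. Order points coordinate by coordinate, and call a set a \emph{down-set} if with each point it contains all smaller ones. A \emph{diagram} is a finite down-set of $\Z_{\ge0}^N$, and its points are its \emph{cells}. Let $p_d(n)$ be the number of diagrams with $n$ cells. Then $p_1(n)$ is the number of partitions with which Euler's memoir ends, and $p_2(n)$ counts plane partitions. The numbers
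\[
p_3(n)=1,\ 4,\ 10,\ 26,\ 59,\ 140,\ \dots
\]
count solid partitions. In general $p_d(n)$ is the number of monomial ideals of colength $n$ in $N$ variables.

2. Euler found the generating function for $d=1$ and MacMahon that for $d=2$. From these products Hardy and Ramanujan, and then Wright, obtained
\[
\log p_1(n)\sim\pi\sqrt{2/3}\;n^{1/2},\qquad \log p_2(n)\sim3\bigl(\zeta(3)/4\bigr)^{1/3}n^{2/3}.
\]
The limiting shape of a random diagram is also known in these two cases.\footnote{Hardy and Ramanujan, Proc. London Math. Soc. (1918); Wright, Quart. J. Math. (1931). For the shapes: Vershik, Funct. Anal. Appl. (1996); Cerf and Kenyon, Comm. Math. Phys. (2001); Okounkov and Reshetikhin, J. Amer. Math. Soc. (2003).} For $d\ge3$ MacMahon proposed a product which is wrong already at $n=6$, and no replacement is known. Bhatia, Prasad and Arora showed that $\log p_d(n)$ has the order of $n^{d/N}$. For large $n$, Yeliussizov bounded the ratio below by $N\log2/(N!)^{1/N}-o(1)$, and Oganesyan bounded it above by a large absolute constant.\footnote{Atkin, Bratley, Macdonald and McKay, Proc. Cambridge Philos. Soc. (1967); Bhatia, Prasad and Arora, J. Phys. A (1997); Yeliussizov, \emph{Bounds on the number of higher-dimensional partitions}; Oganesyan, \emph{Bounds for the number of multidimensional partitions}.} To my knowledge the following problem has remained open for every $d\ge3$.

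\emph{To decide whether $n^{-d/N}\log p_d(n)$ has a limit, and whether large diagrams have a definite shape.}

3. Both answers are affirmative. In \S7 we construct a region $\Gamma\subset\R_{\ge0}^N$ of finite positive volume $V$, whose complement in the orthant is convex. We shall prove three theorems.

\medskip
I. \emph{For every $d\ge1$,}
\[
\log p_d(n)\sim c_d\,n^{d/(d+1)},\qquad c_d=(d+1)V^{1/(d+1)}.
\]

II. \emph{Choose a diagram with $n$ cells uniformly at random, replace each cell $z$ by the cube $z+[0,1)^N$, and dilate by $(V/n)^{1/N}$. For each $\eta>0$ there is $\theta>0$ such that, for large $n$, the result differs from $\Gamma$ by a set of volume less than $\eta$, except with probability at most $\exp(-\theta n^{d/N})$.}

\medskip
III. \emph{As $d\to\infty$,}
\[
c_d=e\log2+O(d^{-1/4}\log d),\qquad e\log 2=1.884\ldots
\]

4. Several of the tools are borrowed. The local entropy of \S7, the gluing of \S11 and the count of \S13 follow the variational method of Cohn, Kenyon and Propp, which Sheffield and Lammers and Tassy carried out for bounded regions in all dimensions. That the optimal shape should be dual to the entropy is Shlosman's form of the Wulff construction, familiar for $d=2$ from Kenyon, Okounkov and Sheffield. The encoding of \S\S17--18 descends from the work of Kleitman and Markowsky on Dedekind's problem.\footnote{Cohn, Kenyon and Propp, J. Amer. Math. Soc. (2001); Sheffield, \emph{Random surfaces}, Ast\'erisque 304; Lammers and Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}; Shlosman, Russian Math. Surveys (2001); Kenyon, Okounkov and Sheffield, Ann. of Math. (2006); Kleitman, Proc. Amer. Math. Soc. (1969); Kleitman and Markowsky, Trans. Amer. Math. Soc. (1975).} What has to be added is control of the unbounded arms of a diagram, a solution of the extremal problem that needs no formula for the entropy, and the inequality of \S17, which is uniform in the dimension. The proofs of I, II and III use none of the cited results.

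5. Write $e_1,\dots,e_N$ for the unit vectors and $\one$ for their sum. For $u\in\R^N$ let $\max u$ and $\min u$ be its extreme coordinates, and put $\|u\|=\max u-\min u$. A \emph{height function} is a function on $\R^N$, or an integer-valued function on $\Z^N$, satisfying
\begin{equation}
\varphi(y)-\varphi(x)\le\max(x-y). \tag{1}
\end{equation}
Equivalently, it is non-increasing and $\varphi(x+t\one)=\varphi(x)-t$. It is thus determined by one value on each \emph{diagonal} $x+\R\one$. We label the diagonals by their points with $x_N=0$ and identify these with $\R^d$. All integrals are taken over this $\R^d$ or a part of it.

A real height function is Lipschitz, and almost everywhere its \emph{slope} $-\nabla\varphi$ lies in
\[
\Sigma=\{s\in\R^N_{\ge0}:s_1+\dots+s_N=1\}.
\]
Rounding it up gives an integer height function. Integer height functions $H$ correspond to the nonempty proper down-sets $\{H>0\}$ of $\Z^N$, and $H(z)-H(z+e_i)$ is always $0$ or $1$. Integer values prescribed on a set $S$ and satisfying (1) there extend to a height function, namely
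\begin{equation}
H(z)=\min_{y\in S}\bigl(H(y)+\max(y-z)\bigr). \tag{2}
\end{equation}

6. To a diagram $\lambda$ attach the height function $H_\lambda$ of the down-set $\lambda\cup(\Z^N\setminus\Z_{\ge0}^N)$. The empty diagram gives $\varphi_0(z)=-\min z$, and $H_\lambda-\varphi_0$ is the number of cells on each diagonal.

Conversely, let $H=\varphi_0$ outside finitely many diagonals. If $z_j=\max z$, then $\varphi_0$ is constant on the ray $z+ke_j$, $k\ge0$, while $H$ does not increase. Hence $H\ge\varphi_0$, and $H$ comes from a diagram.

Replacing cells by cubes extends $H_\lambda$ to a real height function, with $\int(H_\lambda-\varphi_0)=|\lambda|$. Adding a cell at the end of the first axis shows that $p_d(n)$ is non-decreasing.

7. A \emph{pattern} is the restriction of an integer height function to the block $B_m=\{0,\dots,m-1\}^d$. For $s\in\Sigma$ let $A_m(s,\varepsilon)$ be the number of patterns with $|H(z)+\la s,z\ra|\le\varepsilon m$ throughout $B_m$. Put
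\[
\sigma(s)=\lim_{\varepsilon\to0}\ \limsup_{m\to\infty}\ m^{-d}\log A_m(s,\varepsilon).
\]
Then $0\le\sigma\le\log2$. Also $\sigma$ is upper semicontinuous, since $A_m(s',\varepsilon)\le A_m(s,2\varepsilon)$ for $s'$ near $s$. Define
\[
R(x)=\max_{s\in\Sigma}\bigl(\sigma(s)-\la s,x\ra\bigr),\qquad \Gamma=\{x\in\R^N_{\ge0}:R(x)>0\}.
\]
The function $R$ is a convex height function, $R\ge\varphi_0$, and the volume of $\Gamma$ is $V=\int(R-\varphi_0)$.

The half-space $\sum z_i<0$ remains a down-set when any subset of the layer $\sum z_i=0$ is added. This layer meets one diagonal in $N$, so $\sigma(\one/N)\ge(\log2)/N$. Therefore $\Gamma$ contains the simplex $\sum x_i<\log2$, and
\begin{equation}
V\ge(\log2)^N/N!. \tag{3}
\end{equation}

8. Upper bounds for $\sigma$ come from finite counts. Let $\lambda^-\subset\lambda^+$ be down-sets of $\Z^N$ with $W=\lambda^+\setminus\lambda^-$ finite. Let $J(W)$ be the number of down-sets between them, and $F_i$ the number of lines in direction $e_i$ which meet $W$.

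\emph{If $x\in\R^N_{\ge0}$ and $\log J(W)\le\sum x_iF_i$ for all such $W$, then $\sigma(s)\le\la s,x\ra$ for all $s$; that is, $R(x)\le0$.}

Call a diagonal of $B_m$ interior if its translates by all the $\pm e_i$ are diagonals of $B_m$. The patterns counted by $A_m(s,\varepsilon)$ have $\exp(O(m^{d-1}\log m))$ possible restrictions to the other diagonals of $B_m$. Fix one restriction, and a height function which realizes it. Every pattern with this restriction, completed by that function outside $B_m$, is a height function, because monotonicity concerns only neighbouring points. The completions are finite in number and closed under maximum and minimum. Let $\lambda^\pm$ be the down-sets of the largest and the smallest, and $H^-$ the smallest itself. Then $W$ lies on interior diagonals.

On a line in direction $e_i$ which meets $W$, let $z$ be the last point of $\lambda^-$. Then $z+e_i\in W$, $H^-(z)=1$ and $H^-(z+e_i)=0$. Different lines give different diagonals. Hence $F_i$ is at most the total drop of $H^-$ along the maximal runs of diagonals of $B_m$ in direction $e_i$. There are $O(m^{d-1})$ runs, and their ends are not interior, so
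\[
F_i\le s_im^d+O(\varepsilon m^d).
\]
The assertion follows on letting $m\to\infty$ and then $\varepsilon\to0$.

9. Consider a plane parallel to $e_i$ and $e_j$, in which $W$ meets $r$ lines of the first direction and $c$ of the second. A down-set has at most $\binom{r+c}r$ traces on the part of $W$ in this plane. If $e^{-a}+e^{-b}\le1$, this number is at most $e^{ar+bc}$. Multiplying over the planes gives $\log J(W)\le aF_i+bF_j$, and so $\sigma(s)\le as_i+bs_j$.

Letting $b\to0$, we see that \emph{$\sigma$ vanishes on the boundary of $\Sigma$}. We also obtain
\begin{equation}
e^{-\min x}+e^{-\max x}>1\qquad(x\in\Gamma). \tag{4}
\end{equation}
Thus $\min x\le2e^{-\max x}$ whenever $x\in\Gamma$ and $\max x\ge1$, and $V$ is finite.

10. We now construct many diagrams. Take distinct slopes $s^1,\dots,s^k$ in the interior of $\Sigma$, and put
\[
\psi(x)=\max\Bigl(\varphi_0(x),\ \max_j\bigl(\sigma(s^j)-\la s^j,x\ra\bigr)\Bigr),\qquad g=\psi-\varphi_0 .
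\]
The function $g$ has compact support in $\R^d$. By \S9, wherever $R(x)>\varphi_0(x)$ the maximum defining $R(x)$ is attained at an interior slope. Taking such slopes for a countable dense set of $x$, we can make $\psi$ increase to $R$. So $\int g$ can be made as close to $V$ as we wish.

Let $D_j$ be the open polytope on which the $j$th linear function strictly exceeds the others and $\varphi_0$. Almost everywhere on $D_j$ we have $g-\la x,\nabla g\ra=\sigma(s^j)$, because $\varphi_0$ is homogeneous of degree one. Integration by parts gives
\begin{equation}
\sum_j\sigma(s^j)\,|D_j|=\int\bigl(g-\la x,\nabla g\ra\bigr)=N\int g. \tag{5}
\end{equation}

11. Let $\mu>0$ be the least coordinate of the $s^j$. Fix a small $\delta>0$ and put $\varepsilon=\mu\delta/2$. Choose $m_j\ge4/(\mu\delta)$ with
\[
\log A_{m_j}(s^j,\varepsilon)\ge(\sigma(s^j)-\delta)m_j^d .
\]
For large $L$ put $G(z)=L\psi(z/L)$. In $LD_j$ place integer translates of $B_{m_j}$, each surrounded by a collar of width $\delta m_j$ in the supremum norm. We require the collared blocks to be disjoint and to lie in $LD_j$. There is room for $(1-O(\delta))|D_j|L^d/m_j^d$ of them.

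On each block put any of the patterns just counted, raised by an integer so that $|H-G|\le\varepsilon m_j+1$. Outside all the collared blocks put $H=\lceil G\rceil$.

These values satisfy (1). This is clear for two points of one block, and for two points outside the collared blocks. In the remaining cases the segment between the points crosses the collar of each block containing one of them. For $u\in\R^d$ we have
\[
\la s^j,u\ra\le\max u-\mu\|u\|,
\]
and $\|u\|$ is at least the supremum norm of $u$. So each crossing leaves a margin of $\mu\delta m_j\ge\varepsilon m_j+2$ in the inequality (1) for $G$. This absorbs the differences $H-G$.

Extend $H$ by (2). By \S6 it is the height function of a diagram. It differs from $G$ by an amount bounded independently of $L$, so the diagram has $L^N\int g+O(L^d)$ cells. By (5), the logarithm of the number of diagrams so obtained is at least $(N\int g-O(\delta))L^d$.

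There are at most $(n+1)p_d(n)$ diagrams with at most $n$ cells. Take $L\sim(n/\int g)^{1/N}$ so that all our diagrams are among them. Letting $\delta\to0$ and then $\int g\to V$, we find
\begin{equation}
\liminf_{n\to\infty}n^{-d/N}\log p_d(n)\ge NV^{1/N}. \tag{6}
\end{equation}

12. For the opposite inequality put $L=(n/V)^{1/N}$ and $Q=Q_T=[-T,T]^d$. The arms of a diagram may hold much of its volume, but they offer few choices.

\emph{For large $n$, the functions $H_\lambda$ with $|\lambda|=n$ have at most $\exp(\varepsilon_TL^d)$ restrictions to the complement of $LQ_T$, where $\varepsilon_T\to0$ as $T\to\infty$.}

Let $E$ be the set of pairs $(v,j)$, with $v$ a diagonal, such that
\[
\|v\|>TL,\qquad v_j=\max v,\qquad H_\lambda(v)-H_\lambda(v+e_j)=1.
\]
Outside $LQ$ we have $\|v\|>TL$. Summing the drops along the ray of \S6 then recovers $H_\lambda(v)-\varphi_0(v)$ from $E$. So it suffices to count the sets $E$.

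For $(v,j)\in E$, take the point $z$ of the diagonal $v$ with $H_\lambda(z)=1$. Then $z+e_j$ lies in the orthant, and so does $z$. Thus $z$ is the last cell of a column of $\lambda$ in direction $e_j$, of length $z_j+1>\|v\|$. Parallel columns are disjoint, so $\sum_E\|v\|\le Nn$. For any $\tau>0$, the number of sets $E$ is therefore at most
\[
e^{\tau Nn}\prod_{\|v\|>TL}\bigl(1+e^{-\tau\|v\|}\bigr)^N .
\]
With $\tau=T^{-1/2}/L$ its logarithm is
\[
O\Bigl(T^{-1/2}+\int_T^\infty r^{d-1}e^{-r/\sqrt T}\,dr\Bigr)L^d,
\]
as required.

13. Inside the cube the count is governed by $I_Q(\varphi)=\int_Q\sigma(-\nabla\varphi)$.

\emph{For a real height function $\varphi$ and $\delta>0$ there is $\xi>0$ with the following property. For large $L$, the integer height functions with $|H(z)-L\varphi(z/L)|\le\xi L$ on $LQ$ have at most $\exp((I_Q(\varphi)+\delta)L^d)$ restrictions to $LQ$.}

Let $\delta'>0$. Almost every $x\in Q$ is both a point of differentiability of $\varphi$ and a Lebesgue point of $\sigma(-\nabla\varphi)$. Let $s$ be the slope there, and choose $\varepsilon$ so that $\log A_m(s,\varepsilon)\le(\sigma(s)+\delta')m^d$ for all large $m$. On every sufficiently small cube centred at $x$, of side $r$, the function $\varphi$ is within $\varepsilon r/4$ of its tangent plane. On the same cubes the mean of $\sigma(-\nabla\varphi)$ is within $\delta'$ of $\sigma(s)$.

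By Vitali's theorem, finitely many disjoint such cubes cover $Q$ up to measure $\delta'$. Let $\xi$ be the least of the corresponding numbers $\varepsilon r/4$. Each dilated cube contains a block of side $m=\lfloor rL\rfloor$. On this block $H$ is, up to a fixed integer constant, one of the patterns counted by $A_m(s,\varepsilon)$.

At most $2\delta'L^d$ lattice points of $LQ$ remain. Taken in a suitable order, each has two possible values once a neighbouring value is known. The logarithm of the whole count is at most $(I_Q(\varphi)+2\delta'|Q|+2\delta')L^d$, which proves the assertion.

14. Let $\mathcal F$ be the set of real height functions with $\varphi\ge\varphi_0$ and $\int(\varphi-\varphi_0)\le V$. It is compact for locally uniform convergence, by the theorems of Arzel\`a--Ascoli and Fatou. It contains the \emph{profile} $H_\lambda(Lx)/L$ of every diagram with $n$ cells.

Cover a closed subset $\mathcal F'\subset\mathcal F$ by finitely many of the neighbourhoods of \S13, and apply \S12. The number of diagrams with $n$ cells and with profile in $\mathcal F'$ is then at most
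\begin{equation}
\exp\Bigl(\bigl(\sup_{\mathcal F'}I_{Q_T}+\varepsilon_T+o(1)\bigr)L^d\Bigr). \tag{7}
\end{equation}

To bound $I_Q$, put
\[
D(x,s)=R(x)+\la s,x\ra-\sigma(s),
\]
which is non-negative by the definition of $R$. For $\varphi\in\mathcal F$ and $g=\varphi-\varphi_0$ we have, almost everywhere,
\[
\sigma(-\nabla\varphi)+D(x,-\nabla\varphi)=R-\la x,\nabla\varphi\ra=(R-\varphi_0)-\la x,\nabla g\ra .
\]
The divergence theorem gives
\[
-\int_Q\la x,\nabla g\ra=d\int_Qg-T\int_{\partial Q}g\le dV.
\]
Consequently
\begin{equation}
I_Q(\varphi)\le NV-\int_QD(x,-\nabla\varphi). \tag{8}
\end{equation}
Take $\mathcal F'=\mathcal F$ in (7) and let $T\to\infty$. We get $\log p_d(n)\le(NV+o(1))L^d$, and $NVL^d=NV^{1/N}n^{d/N}$. Together with (6), this proves I.

15. The term $D$ in (8) also determines the shape. Fix a cube $Q_0$ and $\eta_0>0$. Let $\mathcal F'$ consist of those $\varphi\in\mathcal F$ with $\max_{Q_0}|\varphi-R|\ge\eta_0$. We claim that there is $\theta_0>0$ such that $\sup_{\mathcal F'}I_{Q_T}\le NV-\theta_0$ for all large $T$.

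Otherwise (8) gives $\varphi_k\in\mathcal F'$ and $T_k\to\infty$ with $\int_{Q_{T_k}}D(x,-\nabla\varphi_k)\to0$. Passing to a subsequence, we may suppose that $\varphi_k\to\varphi\in\mathcal F'$ and that $D(x,-\nabla\varphi_k(x))\to0$ almost everywhere.

The function $D(x,\cdot)$ is lower semicontinuous on the compact set $\Sigma$. If $D(x,s)=0$, the linear function $y\mapsto\sigma(s)-\la s,y\ra$ touches $R$ from below at $x$. So wherever $R$ is differentiable, $-\nabla R(x)$ is the only zero of $D(x,\cdot)$. Hence $\nabla\varphi_k\to\nabla R$ almost everywhere, and boundedly. It follows that $\varphi-R$ is constant. Being integrable it is zero, which contradicts $\varphi\in\mathcal F'$.

Choose $T$ large, with $\varepsilon_T<\theta_0/2$. By (7) and I, the profile of a random diagram lies in $\mathcal F'$ with probability at most $\exp(-\theta_0L^d/3)$ for large $n$. Any other profile $\varphi$ satisfies $\int(\varphi-R)=0$, and hence
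\[
\int|\varphi-R|=2\int\max(R-\varphi,0)\le2\eta_0|Q_0|+2\int_{\R^d\setminus Q_0}(R-\varphi_0).
\]
The left side is the volume of the symmetric difference in II. Choosing first $Q_0$ and then $\eta_0$ makes it less than $\eta$. This proves II.

16. For example, when $d=1$ the patterns are lattice paths, and $\sigma(s)=-s_1\log s_1-s_2\log s_2$. Then $\Gamma$ is the region $e^{-x_1}+e^{-x_2}>1$, of area $\pi^2/6$, and $c_1=\pi\sqrt{2/3}$, as it should be. For $d=2$, comparison with Wright's formula gives $V=\zeta(3)/4$. Beyond this $\sigma$ is not known explicitly, and a second problem arises.

\emph{To find the value approached by $c_d$ as the dimension grows.}

The bound (3), which is Yeliussizov's, gives $c_d\ge e\log2-O(d^{-1}\log d)$. It uses only a single layer of free cells. We shall show that in high dimension almost nothing more can be gained.

17. The following inequality holds in the notation of \S8, with constants independent of $N$.

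\emph{Let $w\in\Sigma$ have all its coordinates at most $\delta$, where $\delta$ is sufficiently small. Then}
\begin{equation}
\log J(W)\le\kappa\sum_iw_iF_i,\qquad\kappa=\log2+O\bigl(\delta^{1/3}\log(1/\delta)\bigr). \tag{9}
\end{equation}

The constant $\log2$ cannot be lowered, as a one-point set $W$ shows. For the proof put $F=\sum w_iF_i$ and $\rho=\delta^{1/3}$. Number the directions so that $F_1\le F_2\le\cdots$. Since $F\ge(1-2\delta)F_3$, each of $F_1,F_2,F_3$ is at most $2F$.

By a \emph{plane} we now mean a coset of $\Z e_1+\Z e_2$ which meets $W$. Its \emph{length} $\ell$ is the number of its lines in directions $e_1,e_2$ which meet $W$. The lengths add up to $F_1+F_2\le4F$.

Fix a down-set $\lambda$ between $\lambda^-$ and $\lambda^+$. Choose each plane independently with probability $\rho$. Let $\Lambda\subset\lambda$ be the down-set generated by $\lambda^-$ and the points of $\lambda$ in the chosen planes. For $z\in\lambda\cap W$ put
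\[
\beta(z)=\sum_{i:\ z+e_i\in\lambda}w_i,\qquad\text{and let}\qquad X=\sum_{z\in\lambda\setminus\Lambda}\beta(z).
\]

Let $r(z)$ be the number of points of $\lambda$ beyond $z$ in direction $e_3$. The points $z+ke_3$ with $0\le k\le r(z)$, and the points $z+e_i\in\lambda$ with $i\ge4$, all lie in $W$ and in different planes. There are at least $r(z)+\beta(z)/\delta-2$ of them. If any of these planes is chosen, then $z\in\Lambda$. Therefore
\[
\Pr(z\notin\Lambda)\le4(1-\rho)^{r(z)}e^{-\beta(z)/\rho^2}.
\]

Each line in direction $e_i$ has at most one last point of $\lambda$, so $\sum_{z\in\lambda\cap W}(1-\beta(z))\le F$. Hence at most $2F$ points have $\beta\le\frac12$. Each contributes at most $4\beta e^{-\beta/\rho^2}\le2\rho^2$ to the mean of $X$. The points with $\beta>\frac12$, summed along the lines in direction $e_3$, contribute at most
\[
4F_3\,\rho^{-1}e^{-1/(2\rho^2)}\le\rho^2F.
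\]
So $X$ has mean at most $5\rho^2F$. The total length of the chosen planes has mean at most $4\rho F$. By Markov's inequality, some choice of planes has $X\le15\rho^2F$ and total length at most $12\rho F$. Fix such a choice for each $\lambda$.

18. For $z\in W\setminus\Lambda$ put
\[
\gamma(z)=\sum_{i:\ z-e_i\notin\Lambda}w_i,\qquad\text{and let}\qquad C=\{z\in W\setminus\Lambda:\gamma(z)\le\rho\}.
\]
The set $C$ depends only on $\Lambda$. Each line in direction $e_i$ has at most one first point outside $\Lambda$, so $(1-\rho)|C|\le F$.

Counting neighbouring pairs in $\lambda\setminus\Lambda$ in two ways gives $\sum_{z\in\lambda\setminus\Lambda}\gamma(z)=X$. Thus at most $15\rho F$ points of $\lambda\setminus\Lambda$ lie outside $C$. Call them exceptional.

We record three things about $\lambda$.

First, we record the chosen planes and the traces of $\lambda\cap W$ on them. These determine $\Lambda$ and $C$. By \S9 a plane of length $\ell$ has at most $2^\ell$ traces. So the number of possibilities is at most
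\[
(2/\rho)^{12\rho F}\prod_{\text{planes}}(1+\rho^{\ell})\le(2/\rho)^{12\rho F}e^{4\rho F}.
\]

Second, we record $\lambda\cap C$, with at most $2^{F/(1-\rho)}$ possibilities.

Third, we record the number of exceptional points on each line in direction $e_1$ which meets $W$. These are $F_1$ non-negative integers with sum at most $15\rho F$. They have at most $\rho^{-15\rho F}(1-\rho)^{-F_1}$ possibilities.

The three records give the number of points of $\lambda\cap W$ on each line in direction $e_1$, and hence determine $\lambda$. Multiplying the three bounds proves (9).

19. By \S8, the inequality (9) gives $R(\kappa w)\le0$ for every $w$ of the kind considered. Since $R$ is non-increasing, every $x\in\Gamma$ satisfies
\[
\sum_i\min(x_i,\kappa\delta)<\kappa .
\]
Take $N$ large, $\delta=N^{-3/4}$ and $k=\lfloor N^{3/4}\rfloor$. Then at most $k$ coordinates of $x$ reach $\kappa\delta$, and the others have sum less than $\kappa$. The least coordinate is among the others. By (4) it is at most $2e^{-r}$, where $r=\lfloor\max x\rfloor$.

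Summing over the set of large coordinates, the position of the least one, and $r$, we obtain
\[
V\le\sum_{j\le k}\binom Nj\sum_{r\ge0}(r+1)^j\cdot2Ne^{-r}\cdot\frac{\kappa^{N-j-1}}{(N-j-1)!}\le N^{O(k)}\,\frac{\kappa^N}{N!}.
\]
Here we used $\sum_r(r+1)^je^{-r}\le e^2j!$. Now $\kappa=\log2+O(N^{-1/4}\log N)$, so Stirling's formula gives
\[
c_d=NV^{1/N}\le e\log2+O(N^{-1/4}\log N).
\]
Together with (3), this proves III.

20. One question remains which these arguments do not settle. MacMahon's product, though inexact, might still have given the right exponential growth. That would mean $V=\zeta(d+1)/d^d$, or
\[
c_d=\frac{d+1}d\bigl(d\,\zeta(d+1)\bigr)^{1/(d+1)}.
\]
This is true for $d=1$ and $d=2$. As Yeliussizov observed, it is false for $d\ge7$. The right side tends to $1$, so by III the true constant is larger by a factor tending to $e\log2$. For solid partitions the formula gives $1.7898\ldots$, whereas the simulations of Destainville and Govindarajan\footnote{\emph{Estimating the asymptotics of solid partitions}, J. Stat. Phys. (2015).} indicate $c_3\approx1.822$. It seems likely that $V>\zeta(d+1)/d^d$ for every $d\ge3$. I have not proved this for $d=3,4,5,6$, and I have found no closed form for $c_d$ with $d\ge3$.

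\end{document}
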